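\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{{\mathbf R}}
\newcommand{\Rc}{{\rm Ric}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\dv}{\mathop{\rm div}}
\newcommand{\NC}{{\rm NC}}
\newcommand{\NI}{{\rm NI}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\p}{\partial}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A synthetic null energy condition\\ that survives uniform limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the null energy condition is preserved when smooth Lorentzian metrics of dimension $n\ge3$ converge locally uniformly to a smooth Lorentzian metric. No bound on derivatives or on timelike Ricci curvature is assumed, and no causality condition. The proof rests on a synthetic null energy condition for continuous metrics, which takes the form of an isoperimetric inequality for light cones. It involves the metric alone, agrees with the classical condition for smooth metrics, and is closed under locally uniform limits. A domain wall shows that McCann's synthetic condition lacks the last property. For smooth weighted spacetimes we show that the $N$-Bakry-\'Emery null energy condition is closed under locally uniform convergence of metric and weight if and only if $N\notin(2,n)$. Finally, we show that the conclusion of Penrose's singularity theorem persists when the metric is merely $C^0$-close, on some open set, to a metric with a trapped surface there.
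\end{abstract}

The null energy condition is the curvature hypothesis behind Penrose's singularity theorem \cite{Penrose} and Hawking's area theorem \cite{HE}. In its geometric form it reads
\begin{equation}\tag{NC}
\Rc(v,v)\ge0\qquad\mbox{for every null vector }v.
\end{equation}
McCann \cite{McCann} showed that (NC) is equivalent to the existence of a lower bound for the timelike Ricci curvature on each compact set. Combining this with the theory of Cavalletti \& Mondino \cite{CM}, he obtained a condition $\NC^e_q(N)$ which makes sense on metric-measure spacetimes and is consistent with (NC). He also showed that it is unstable: the timelike bounds can degenerate along a sequence, and the limit need not inherit the condition. The limit measure in his example consists of two atoms. This leaves a basic question open. If smooth metrics $g_j$ satisfying (NC) converge uniformly to a \emph{smooth} metric $g$, must $g$ satisfy (NC)? For lower bounds on Riemannian scalar curvature the analogous statement is a theorem of Gromov \cite{Gromov}; see also Bamler \cite{Bamler}.

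Two lines of later work come closest to this question. Mondino, Ryborz \& S\"amann \cite{MRS} prove that a bound $\Rc_{g_j}(v,v)\ge K|g_j(v,v)|$ on timelike vectors passes to locally uniform limits of uniformly globally hyperbolic metrics. Their constant $K$ must be independent of $j$, and (NC) provides no such constant. Cavalletti, Manini \& Mondino \cite{CMM1,CMM2,CMM3}, after work of Ketterer \cite{Ketterer}, formulate the null energy condition by optimal transport inside null hypersurfaces and prove that their formulation is stable. There the objects which converge are hypersurfaces equipped with a measure and with a gauge that prescribes the affine parameter. Uniform convergence of metrics gives no direct control of these data, since the affine parameter of a null geodesic is defined through the Christoffel symbols. The difficulty of recovering it in low regularity is studied by Burgos, Garc\'\i a-Heveling \& Graf \cite{BGG}. Much earlier, Green \& Wald \cite{GW} treated limits under the weak energy condition, assuming among other things uniform bounds on the first derivatives of the metrics.

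We answer the question affirmatively in all dimensions $n\ge3$, with no further hypothesis (Corollary \ref{C:closed}). More generally, we introduce a condition (NI) on continuous Lorentzian metrics which requires no auxiliary data, is closed under locally uniform convergence (Theorem \ref{T:stable}), and is equivalent to (NC) for smooth metrics (Theorem \ref{T:consistent}). McCann's condition is not closed in this sense, even for finite $N$, trivial weight and a Lipschitz limit (Example \ref{E:wall}). For smooth weighted limits we determine exactly which values of the synthetic dimension give a closed condition (Theorem \ref{T:weighted} and Example \ref{E:sharp}). They include the whole range $n\le N\le\infty$ in which $\NC^e_q(N)$ has smooth examples. Lastly, although being trapped is a condition on first derivatives of the metric, we show that the incompleteness it causes cannot be removed by a $C^0$-small change near the trapped surface, as long as Penrose's other hypotheses hold (Theorem \ref{T:Penrose}).

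The idea is to eliminate the affine parameter. Let an observer emit light for an interval of proper time. The light fills a shell, whose volume is controlled by the metric in $C^0$. The area of the wavefronts, integrated over the time of emission, is the flux of the gradient of the retarded time. This flux is \emph{linear} in the derivatives of a monotone function, so it too passes to uniform limits. Raychaudhuri's inequality bounds the area by a power of the volume. For small cones the deficit in this bound is the average of $\Rc(v,v)$ over the observer's sky, and boosting the observer isolates a single null direction.

The comparison along individual light rays is classical. It underlies the light-cone theorem of Choquet-Bruhat, Chru\'sciel \& Mart\'\i n-Garc\'\i a \cite{CCM} and the area and volume comparisons of Grant \cite{Grant}, which are phrased using the affine parameter. Trading distance for enclosed volume is familiar from isoperimetric profiles \cite{BP}, and Gibbons \& Solodukhin \cite{GS} detected curvature through isoperimetric ratios of small causal diamonds. Monotonicity along causal curves is used as a substitute for regularity in the calculus of Beran et al.\ \cite{Octet}.

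Section \ref{S:cones} defines the area and volume for continuous metrics and studies their convergence. Section \ref{S:smooth} computes them for smooth metrics. The synthetic condition appears in Section \ref{S:NI}, weights in Section \ref{S:weights}, and trapped surfaces in Section \ref{S:Penrose}.

\section{Light cones of continuous metrics}\label{S:cones}

Throughout, $n\ge3$, the signature is $(+-\ldots-)$, and smooth means $C^\infty$. We write $x=(t,y)\in\R\times\R^{n-1}$, denote the Minkowski metric by $\eta=dt^2-|dy|^2$, and let $\omega$ be the area of the unit sphere $S^{n-2}$. Set
$$
Z:=\{0\le t\le1,\ |y|\le2\},\qquad \gamma(s):=(s,0).
$$

\begin{definition}[Upright metrics and windows]\label{D:window}
A continuous Lorentzian metric $g$ defined near $Z$ is {\bf upright} if, at each point of $Z$, nonzero vectors $v=(v^0,\vec v)$ satisfy
\begin{equation}\label{upright}
g(v,v)>0\ \mbox{ when }|\vec v|\le\tfrac12|v^0|,\qquad g(v,v)<0\ \mbox{ when }|\vec v|\ge2|v^0|.
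\end{equation}
A {\bf window} in a manifold with a continuous Lorentzian metric is a smooth open embedding of a neighbourhood of $Z$ under which the metric pulls back to an upright one.
\end{definition}

Condition \eqref{upright} is convex in $g$, and open for uniform convergence on $Z$. We time-orient upright metrics by $\p_t$. Let $J^+(\gamma(s))\subset Z$ consist of $\gamma(s)$ and the points reached from it by future-directed causal Lipschitz curves. Let $I^+(\gamma(s))\subset Z$ consist of the points reached by future-directed piecewise $C^1$ timelike curves. The first set is closed, the second is relatively open, and both lie in the cone $\{|y|\le2t\}$. If upright metrics $g_j$ converge uniformly on $Z$ to an upright metric $g$, then:
\begin{itemize}
\item[(F1)] if $x\in I^+_g(\gamma(s))$, then $x\in I^+_{g_j}(\gamma(s))$ for all large $j$;
\item[(F2)] if $x\in J^+_{g_j}(\gamma(s_j))$ for infinitely many $j$ and $s_j\to s$, then $x\in J^+_g(\gamma(s))$.
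\end{itemize}
The first fact holds because the tangent vectors of a piecewise $C^1$ curve form a compact set. The second is the limit curve theorem. Indeed, causal curves are $2$-Lipschitz graphs $t\mapsto(t,y(t))$, and being causal means that $\dot y$ lies in a solid ellipsoid depending continuously on the metric. Since ellipsoids are convex, this constraint passes to uniform limits.

Fix $0<b<1$. The proper time along $\gamma$ is $\tau(s):=\int_0^s g(\dot\gamma,\dot\gamma)^{1/2}$, and we set $L:=\tau(b)$. With the convention $\sup\emptyset=0$, define
\begin{align*}
u_-(x)&:=\sup\{\tau(s)\mid 0\le s\le b,\ x\in I^+(\gamma(s))\},\\
u_+(x)&:=\sup\{\tau(s)\mid 0\le s\le b,\ x\in J^+(\gamma(s))\}.
\end{align*}
For smooth metrics $u_-=u_+$ by the push-up property. For continuous metrics the light cones can have interior \cite{CG}, so we allow some freedom.

\begin{definition}[Retarded time]
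A {\bf retarded time} for $(g,b)$ is a function $u\in L^1(Z)$ such that $u_-\le u\le u_+$ a.e., and $Xu\ge0$ as a distribution for every smooth future timelike vector field $X$ on an open subset of the interior of $Z$.
\end{definition}

The function $u_-$ is nondecreasing along timelike curves, hence is a retarded time. For smooth $g$ it is the only one. Taking $X=\p_t\pm\frac12\p_{y^i}$ shows that the derivatives of any retarded time are measures on the interior of $Z$, with
\begin{equation}\label{BV}
|\p_{y^i}u|\le2\,\p_tu,\qquad \p_tu({\rm int}\,Z)\le L\,|\{|y|\le2\}|.
\end{equation}

A {\bf test function} will mean a continuous $\chi:[0,1]\to[0,\infty)$ with $\chi(0)=\chi(1)=0$.

\begin{definition}[Mean area and volume]
The {\bf shell} of $(g,b)$ is the set $\Sigma:=J^+(\gamma(0))\setminus I^+(\gamma(b))$. For a retarded time $u$ and a test function $\chi$, put
\begin{align}
\mu&:=\frac1{\omega L}\,\vol_g|_\Sigma,\qquad \cW(T):=\mu(\{t\le T\}),\label{volume}\\
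\cA(\chi)&:=\frac1{\omega L}\int_{{\rm int}\,Z}\chi(t)\,|\det g|^{1/2}\sum_{\nu=0}^{n-1}g^{0\nu}\,d(\p_\nu u).\label{area}
\end{align}
\end{definition}

When $u$ is Lipschitz, the integral in \eqref{area} is $\int\chi(t)\,g(\nabla t,\nabla u)\,d\vol_g$. Lemma \ref{L:rays} will explain why it is an area.

\begin{lemma}[Convergence of area and volume]\label{L:compact}
Let upright metrics $g_j$ converge uniformly on $Z$ to an upright metric $g$, and let $u_j$ be a retarded time for $(g_j,b)$. Then
\begin{equation}\label{usc}
\limsup_{j\to\infty}\int f\,d\mu_j\le\int f\,d\mu
\end{equation}
for every bounded Borel function $f\ge0$. A subsequence of $u_j$ converges in $L^1$ to a retarded time $u$ for $(g,b)$, and along it $\cA_j(\chi)\to\cA(\chi)$ for all test functions. If $g$ is smooth, the whole sequence converges.
\end{lemma}

\begin{proof}
We have $\tau_j\to\tau$ uniformly, so $L_j\to L>0$. By (F1) and (F2), a point lying in infinitely many shells $\Sigma_j$ lies in $\Sigma$. The volume densities converge uniformly, so the reverse Fatou lemma gives \eqref{usc}.

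By \eqref{BV} the functions $u_j$ are bounded in $BV$. A subsequence converges in $L^1$ and a.e.\ to some $u$, with $Du_j\to Du$ weakly-$*$ as measures. Facts (F1) and (F2) give $\liminf u_{-,j}\ge u_-$ and $\limsup u_{+,j}\le u_+$, whence $u_-\le u\le u_+$ a.e. A vector field which is $g$-timelike on a compact set is $g_j$-timelike there for large $j$, so $Xu\ge0$ passes to the limit. Thus $u$ is a retarded time.

The measures $Du_j$ have bounded mass and are carried by the cone $\{|y|\le2t\}$. This cone meets $\p Z$ only where $t\in\{0,1\}$, and $\chi$ vanishes there. Since the coefficients in \eqref{area} are continuous and converge uniformly, $\cA_j(\chi)\to\cA(\chi)$. The last claim follows from uniqueness of $u$.
\end{proof}

\section{Area versus volume on smooth light cones}\label{S:smooth}

\subsection{Decomposition into light rays}

We first recall some standard facts \cite{BEE,HE}. Let $(M,g)$ be a smooth globally hyperbolic spacetime, and $E_0$ a future unit timelike vector at $p\in M$. For $e$ in the unit sphere $S^{n-2}\subset E_0^\perp$, consider the null geodesic $x_e(\lambda)=\exp_p\lambda(E_0+e)$ with tangent $k=x_e'$. Its {\em cut parameter} $c(e)$ is the supremum of those $\lambda$ for which $x_e(\lambda)$ is defined and lies outside $I^+(p)$. It is a Borel function of $e$. The set $\p I^+(p)=J^+(p)\setminus I^+(p)$ is a Lipschitz hypersurface. The map $(e,\lambda)\mapsto x_e(\lambda)$ is injective and of full rank on $\{0<\lambda<c(e)\}$, and its image covers $\p I^+(p)$ apart from $p$ and the cut points $x_e(c(e))$.

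Let $Y_1,\ldots,Y_{n-2}\perp k$ be the Jacobi fields obtained by varying $e$ in orthonormal directions, and set
$$
A:=|\det g(Y_i,Y_l)|^{1/2},\qquad \phi:=A^{1/(n-2)}.
$$
Raychaudhuri's equation yields
\begin{equation}\label{Ray}
\phi(0)=0,\qquad\phi'(0)=1,\qquad\phi''\le-\frac{\Rc(k,k)}{n-2}\,\phi\quad\mbox{on }(0,c(e)).
\end{equation}

\begin{lemma}[Flux through a light cone]\label{L:flux}
For each smooth compactly supported vector field $X$,
$$
-\int_{I^+(p)}\dv X\,d\vol_g=\int_{S^{n-2}}\int_0^{c(e)}g(X,k)\,A\,d\lambda\,de.
$$
The same formula holds for $I^-(p)$ with past-directed rays.
\end{lemma}

\begin{proof}
The graph of $c$ is a Lebesgue null subset of $S^{n-2}\times\R$, so the cut points have zero $(n-1)$-dimensional Hausdorff measure. By the divergence theorem and the area formula, the left side is therefore the integral of $\pm\vol_g(X,k,Y_1,\ldots,Y_{n-2})$ over $\{0<\lambda<c(e)\}$, with the sign that counts inward flux positively. Since $k$ is orthogonal to itself and to each $Y_i$, the Gram determinant of these $n$ vectors has absolute value $g(X,k)^2A^2$. Future timelike vectors point into $I^+(p)$, so the inward side is $\{g(X,k)>0\}$. Reversing the time orientation gives the last claim.
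\end{proof}

Now let $g$ be smooth and upright. Interpolating with $\eta$ outside a neighbourhood of $Z$ extends $g$ to a smooth metric on $\R^n$ satisfying \eqref{upright} everywhere. This extension is globally hyperbolic, since the level sets of $t$ are Cauchy surfaces. Causal curves issuing from $\gamma([0,b])$ remain in $Z$ until $t=1$, so nothing below depends on the extension.

Choose a smooth orthonormal frame along $\gamma$ whose timelike member $E_0$ is the unit tangent. A {\bf ray} is labelled by $z=(\tau,e)\in[0,L]\times S^{n-2}$. It is the geodesic $x_z(\lambda)$, $0<\lambda<c(z)$, leaving $\gamma$ at proper time $\tau$ with tangent $E_0+e$. We write $\E$ for the mean with respect to the probability measure $d\tau\,de/(\omega L)$. For each ray and $0\le T\le1$ define
$$
\lambda(T):=\sup\{0<\lambda<c(z)\mid t(x_z(\lambda))\le T\},\qquad
\rho(T):=\Big((n-1)\int_0^{\lambda(T)}A\,d\lambda\Big)^{\frac1{n-1}}.
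$$
Set $a(T):=\phi(\lambda(T))$ if the ray meets $\{t=T\}$, and $a(T):=0$ otherwise. Thus $\rho$ is a volume radius and $a$ is an area radius. If the ray meets $\{t=T\}$, then
\begin{equation}\label{gap}
\rho(T)^{n-1}-a(T)^{n-1}=(n-1)\int_0^{\lambda(T)}\phi^{n-2}(1-\phi')\,d\lambda.
\end{equation}
Under (NC) we have $\phi'\le1$ by \eqref{Ray}. Consequently
\begin{equation}\label{a<rho}
a(T)\le\rho(T)\quad\mbox{for all rays and all $T$, if (NC) holds on $Z$.}
\end{equation}

\begin{lemma}[Area and volume as means over rays]\label{L:rays}
If $g$ is smooth and upright, then for bounded Borel $f$ and test functions $\chi$,
\begin{gather*}
\int f\,d\mu=\E\int_0^{\lambda(1)}f(x_z)\,A\,d\lambda,\qquad (n-1)\cW(T)=\E\,\rho(T)^{n-1},\\
\cA(\chi)=\int_0^1\chi(T)\,\E\,a(T)^{n-2}\,dT.
\end{gather*}
\end{lemma}

\begin{proof}
Let $p_\tau$ be the point of $\gamma$ at proper time $\tau$, and $\Psi(\tau,e,\lambda):=x_{(\tau,e)}(\lambda)$. By push-up the cones $\p I^+(p_\tau)$, $0\le\tau\le L$, are disjoint, and their parts in $Z$ lie in $\Sigma$. They cover $\Sigma$: a point $x\in\Sigma$ lies on the cone of the largest $\tau\le L$ with $x\in J^+(p_\tau)$. Hence $\Psi$ maps $\{0<\lambda<\lambda(1)\}$ injectively onto a subset of $\Sigma$ of full measure. Because $\p_\tau\Psi$ is a variation through null geodesics, $g(\p_\tau\Psi,k)$ is constant along each ray, and equals $g(E_0,E_0+e)=1$. The Gram determinant from the preceding proof now shows that $\Psi$ has Jacobian $A$. This gives the first two formulas.

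The retarded time is $u=\int_0^L1_{I^+(p_\tau)}\,d\tau$. Lemma \ref{L:flux} identifies the vector measure $|\det g|^{1/2}D1_{I^+(p_\tau)}$. Pair this measure with the continuous field $X=\chi(t)\nabla t$, for which $g(X,k)\,d\lambda=\chi(t)\,dt$, and integrate over $\tau$. The result is the third formula.
\end{proof}

\subsection{The deficit of a small cone}

The arithmetic-geometric mean inequality gives
\begin{equation}\label{Young}
Y(\rho,T):=\frac{T^{n-2}}{n-1}+\frac{n-2}{n-1}\,\frac{\rho^{n-1}}T-\rho^{n-2}\ge0\qquad(\rho\ge0,\ T>0),
\end{equation}
with equality only at $\rho=T$. Fix
$$
\chi_0(T):=T(1-T),\qquad\beta:=\frac12\int_0^1\chi_0(T)\,T^n\,dT.
$$
The {\bf deficit} of a smooth upright metric is
\begin{equation}\label{deficit}
\cD(g,b):=\int_0^1\chi_0(T)\Big[\frac{T^{n-2}}{n-1}+\frac{n-2}T\,\cW(T)\Big]dT-\cA(\chi_0).
\end{equation}
By Lemma \ref{L:rays} it is the mean $\E D$ of the deficits of the individual rays,
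\begin{equation}\label{raydeficit}
D:=\int_0^1\chi_0(T)\big[Y(\rho(T),T)+\rho(T)^{n-2}-a(T)^{n-2}\big]dT.
\end{equation}

Let $(M,g)$ be any smooth Lorentzian manifold and $E_0$ a unit timelike vector at $p$. Complete $E_0$ to an orthonormal basis, thereby identifying $T_pM$ with $\R^n$, and set
$$
\iota_r(x):=\exp_p(rx),\qquad g^r:=r^{-2}\iota_r^*g.
$$
Then $g^r\to\eta$ on $Z$ as $r\to0$, so $\iota_r$ is a window for small $r$. For a symmetric bilinear form $F$ on $T_pM$, denote its average over the sky of $E_0$ by
$$
\langle F\rangle:=\frac1\omega\int_{S^{n-2}}F(E_0+e,E_0+e)\,de.
$$

\begin{lemma}[Small cones detect the averaged curvature]\label{L:small}
Let $\mu^{r,b}$ be the measure \eqref{volume} of $(g^r,b)$, and $f\in C(Z)$. As $r\to0$,
\begin{align*}
\lim_{b\to0}\cD(g^r,b)&=\frac{\beta r^2}{n+1}\langle\Rc_p\rangle+O(r^3),\\
\lim_{b\to0}\int f\,d\mu^{r,b}&=\frac1\omega\int_{S^{n-2}}\int_0^1f(\lambda,\lambda e)\,\lambda^{n-2}\,d\lambda\,de+O(r^2).
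\end{align*}
\end{lemma}

\begin{proof}
For small $r$ the set $\iota_r(Z)$ lies in a convex normal neighbourhood, so no ray is cut before time $1$. Geodesics and Jacobi fields depend smoothly on their initial data. As $b\to0$, the means in Lemma \ref{L:rays} therefore converge boundedly to means over the rays from the origin. These rays are the lines $\lambda\mapsto(\lambda,\lambda e)$, so $\lambda(T)=T$ on them. Taylor expansion of the Jacobi equation gives
$$
A=\lambda^{n-2}\Big(1-\frac{r^2\lambda^2}6\,\Rc_p(E_0+e,E_0+e)+O(r^3)\Big),
$$
uniformly in $e$ and $\lambda\le1$. This proves the second formula. It also shows that
\begin{align*}
\lim_{b\to0}\E\,a(T)^{n-2}&=T^{n-2}\Big(1-\frac{r^2T^2}6\langle\Rc_p\rangle+O(r^3)\Big),\\
\lim_{b\to0}\cW(T)&=T^{n-1}\Big(\frac1{n-1}-\frac{r^2T^2}{6(n+1)}\langle\Rc_p\rangle+O(r^3)\Big).
\end{align*}
Insert these in \eqref{deficit}. The terms independent of $r$ cancel, and $\frac16-\frac{n-2}{6(n+1)}=\frac1{2(n+1)}$ gives the first formula.
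\end{proof}

\begin{lemma}[Boosting the observer]\label{L:boost}
If $\langle F\rangle\ge0$ for every unit timelike $E_0\in T_pM$, then $F(v,v)\ge0$ for every null $v\in T_pM$.
\end{lemma}

\begin{proof}
In an orthonormal basis $E_0,\ldots,E_{n-1}$ we have
$$
(n-1)\langle F\rangle=(n-1)F(E_0,E_0)+\sum_{i\ge1}F(E_i,E_i)=nF(E_0,E_0)-{\rm tr}_gF.
$$
By homogeneity, $nF(v,v)\ge({\rm tr}_gF)\,g(v,v)$ for all timelike $v$. Now let $v$ tend to a null vector.
\end{proof}

\section{A stable synthetic null energy condition}\label{S:NI}

Inequality \eqref{a<rho} suggests the following definition, in which geodesics and their parameters no longer appear.

\begin{definition}[Null isoperimetric condition]\label{D:NI}
A continuous Lorentzian metric on a smooth $n$-manifold satisfies {\bf (NI)} if, in each window and for each $0<b<1$, there is a retarded time for which
\begin{equation}\label{NI}
\cA(\chi)\le\int_0^1\chi(T)\,\big((n-1)\cW(T)\big)^{\frac{n-2}{n-1}}\,dT\qquad\mbox{for all test functions }\chi.
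\end{equation}
\end{definition}

The condition is invariant under diffeomorphisms and inherited by open subsets. It is also invariant under constant rescalings $g\mapsto s^2g$, which multiply both sides of \eqref{NI} by $s^{n-2}$. The constant is sharp, since for $g=\eta$ both sides tend to $\int\chi(T)T^{n-2}dT$ as $b\to0$.

\begin{theorem}[Stability]\label{T:stable}
Let continuous Lorentzian metrics $g_j$ on $M$ converge locally uniformly to a continuous Lorentzian metric $g$. If each $g_j$ satisfies $(\NI)$, then so does $g$.
\end{theorem}

\begin{proof}
A window for $g$ is a window for $g_j$ once $j$ is large. Fix $b$ and choose retarded times $u_j$ satisfying \eqref{NI}. Lemma \ref{L:compact} provides a subsequence and a retarded time for $g$ with $\cA_j(\chi)\to\cA(\chi)$ for all $\chi$. It also gives $\limsup\cW_j(T)\le\cW(T)$ for each $T$. The functions $\cW_j$ are uniformly bounded, so \eqref{NI} passes to the limit by the reverse Fatou lemma.
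\end{proof}

\begin{theorem}[Consistency]\label{T:consistent}
A smooth Lorentzian metric of dimension $n\ge3$ satisfies $(\NI)$ if and only if it satisfies $(\NC)$.
\end{theorem}

\begin{proof}
Assume (NC). In any window, \eqref{a<rho} and Jensen's inequality give
$$
\E\,a(T)^{n-2}\le\E\,\rho(T)^{n-2}\le\big(\E\,\rho(T)^{n-1}\big)^{\frac{n-2}{n-1}}.
$$
By Lemma \ref{L:rays} this yields \eqref{NI}.

Conversely, assume (NI) and fix $p$ and $E_0$. By scale invariance, \eqref{NI} holds for $g^r$ and its unique retarded time whenever $r$ is small. Applying \eqref{Young} with $\rho^{n-1}=(n-1)\cW(T)$ shows that $\cD(g^r,b)\ge0$ for all $b$. Lemma \ref{L:small} gives $\langle\Rc_p\rangle\ge0$. Since $p$ and $E_0$ were arbitrary, Lemma \ref{L:boost} gives (NC).
\end{proof}

Together, the two theorems answer the question posed at the outset.

\begin{corollary}[The null energy condition is $C^0$-closed]\label{C:closed}
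Let smooth Lorentzian metrics $g_j$ on a manifold of dimension $n\ge3$ satisfy $(\NC)$ and converge locally uniformly to a continuous Lorentzian metric $g$. Then $g$ satisfies $(\NI)$, and it satisfies $(\NC)$ on every open set where it is smooth.
\end{corollary}

In particular, suppose a smooth metric violates (NC) at a point, as happens in a traversable wormhole. On any given neighbourhood of that point, all sufficiently $C^0$-close smooth metrics also violate (NC) somewhere, however rapidly they oscillate.

The next example shows that Theorem \ref{T:stable} is false for McCann's conditions $\NC^e_q(N)$ and $w\NC^e_q(N)$. We need only one consequence of the weaker of the two \cite{McCann}. Suppose $\mu_0,\mu_1$ are compactly supported probability measures of finite entropy, and every point in the support of $\mu_0$ chronologically precedes every point in that of $\mu_1$. Such a pair is strongly timelike $q$-dualizable \cite{CM}. Then $w\NC^e_q(N)$ provides a measure on maximizing timelike geodesics from $\mu_0$ to $\mu_1$, parameterized proportionally to proper time, whose midpoints have a law of finite entropy. That law must be absolutely continuous.

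\begin{example}[A domain wall]\label{E:wall}
On $\R^n$ write $\zeta=y^1$ and consider
$$
g_j=\Omega_j^{-2}\eta,\quad\Omega_j=1+\sqrt{\zeta^2+j^{-2}},\qquad\qquad g=\Omega^{-2}\eta,\quad\Omega=1+|\zeta|.
$$
For $n=5$ the Lipschitz metric $g$ is that of Randall \& Sundrum \cite{RS}. The metrics $g_j$ are smooth and globally hyperbolic, and $\Rc_{g_j}(v,v)=(n-2)\Omega_j^{-1}\Omega_j''\,d\zeta(v)^2\ge0$ for null $v$. With their volume measures they satisfy $\NC^e_q(n)$ by McCann's consistency theorem. They converge uniformly to $g$, which therefore satisfies (NI). We claim that $(\R^n,g,\vol_g)$ satisfies $w\NC^e_q(N)$ for no $q$ and $N$.

Let $\mu_0,\mu_1$ be uniform on the balls of radius $\delta$ about $(-1,0)$ and $(1,0)$. It suffices to show that, for small $\delta$, each maximizing timelike geodesic between the balls has its midpoint on the wall $\{\zeta=0\}$. Write such a geodesic as $(t,y(t))$, $t_0\le t\le t_1$, and put $w=(1-|\dot y|^2)^{1/2}$. Comparison with a straight segment shows that its proper time is at least $2-O(\delta)$. Since $\Omega\ge1$, the proper time of each subsegment is at most $\int w\,dt$. Hence $\int(1-w)\,dt=O(\delta)$, $\sup|y|=O(\sqrt\delta)$, and the midpoint occurs at a time $t_*=O(\delta)$.

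Suppose $\zeta(t_*)\ne0$. Near $t_*$ the curve is then a timelike geodesic of a smooth metric. Reflecting $\zeta$ and $t$ if necessary, we may assume $\zeta(t_*)>0$ and $\dot\zeta(t_*)\ge0$. In $\{\zeta>0\}$ the Euler-Lagrange equations of $\int\Omega^{-1}w\,dt$ conserve $\Omega w$ and give $\ddot\zeta=w^2/\Omega>0$. So the curve stays in $\{\zeta>0\}$ after $t_*$, and
$$
\delta\ge\zeta(t_1)\ge\int_{t_*}^{t_1}(t_1-t)\frac{w^2}\Omega\,dt=\frac12-O(\sqrt\delta).
$$
This is impossible for small $\delta$, which proves the claim.
\end{example}

\section{Weighted null energy conditions}\label{S:weights}

For a smooth weight $V$ and $N\in(-\infty,\infty]$, the Bakry-\'Emery tensor is
$$
\Rc^{(N,V)}_g:=\Rc_g+D^2V-\frac1{N-n}\,dV\otimes dV.
$$
When $N=n$ one requires $V$ to be constant, and the tensor is $\Rc_g$. For $N\ne n$ we use a conformal change familiar in this subject; see e.g.\ Woolgar \& Wylie \cite{WW}. If $\tilde g=e^{-2V/(n-2)}g$, then null vectors satisfy
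\begin{equation}\label{conformal}
\Rc^{(N,V)}_g(v,v)=\Rc_{\tilde g}(v,v)-\kappa\,dV(v)^2,\qquad\kappa:=\frac1{n-2}+\frac1{N-n}.
\end{equation}
Note that $\kappa<0$ exactly when $2<N<n$.

For $\kappa>0$ we must pass to the limit in an inequality $\Rc\ge d\Phi\otimes d\Phi$ on null vectors. Its effect on \eqref{Ray} does depend on the affine parameter. The remedy is that a small deficit forces the affine parameter of a ray to be close to the coordinate $t$. We cannot tell in which direction a given ray will travel, so we add a volume term that makes the estimate independent of the direction.

\begin{lemma}[A lower bound for the deficit]\label{L:lower}
Let smooth upright metrics $h_i$ converge to $\eta$, and smooth functions $\Xi_i$ converge to a linear function $\xi$, uniformly on $Z$. Let $b_i,r_i>0$ tend to zero, and suppose that
$$
\Rc_{h_i}(v,v)\ge r_i^2\,d\Xi_i(v)^2\qquad\mbox{for all $h_i$-null vectors $v$ over $Z$.}
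$$
Choose a constant $\Lambda$ with $f:=\Lambda-\xi^2\ge0$ on $Z$, and let $\mu_i$ be the measure \eqref{volume} of $(h_i,b_i)$. Then
$$
\liminf_{i\to\infty}\Big[r_i^{-2}\cD(h_i,b_i)+\beta\int f\,d\mu_i\Big]\ge\frac{\beta\Lambda}{n-1}.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{L:rays}, the bracket is the mean over all rays of
$$
G_i:=r_i^{-2}D_i+\beta\int_0^{\lambda_i(1)}f(x_i(\nu))\,\phi_i(\nu)^{n-2}\,d\nu,
$$
with $D_i$ as in \eqref{raydeficit}. Some ray has $G_i$ no larger than the mean. It therefore suffices to prove $\liminf G_i\ge\beta\Lambda/(n-1)$ for an arbitrary choice of one ray $x_i$ for each $i$. Passing to a subsequence, we may assume that $G_i$ converges to this lower limit and that it is finite. Both terms of $G_i$ are nonnegative, so $D_i\to0$.

1. {\em The affine parameter converges.} By \eqref{a<rho} and \eqref{Young}, the terms $Y(\rho_i,T)$ and $\rho_i^{n-2}-a_i^{n-2}$ in \eqref{raydeficit} are nonnegative. Along a further subsequence both tend to zero a.e. Hence $\rho_i(T)\to T$ and $a_i(T)\to T$ for a.e.\ $T\in(0,1)$. Call such $T$ {\em good}. For good $T$ and large $i$, the ray meets $\{t=T\}$ since $a_i(T)>0$. Concavity of $\phi_i$ gives
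\begin{equation}\label{squeeze}
\frac{a_i(T)}{\lambda_i(T)}\,\nu\le\phi_i(\nu)\le\nu\qquad\mbox{for }0\le\nu\le\lambda_i(T).
\end{equation}
Evaluating the upper bound at the endpoint, and inserting the lower bound in the definition of $\rho_i$, we find
$$
a_i(T)\le\lambda_i(T)\le\rho_i(T)^{n-1}/a_i(T)^{n-2}.
$$
Thus $\lambda_i(T)\to T$ for every good $T$. By \eqref{squeeze}, $\phi_i(\nu)/\nu\to1$ uniformly on $(0,s]$ for each $s<1$. By monotonicity, $t(x_i(\nu))\to\nu$ uniformly there as well.

2. {\em The rays straighten.} Write the ray as a graph $(T,y_i(T))$. Since $h_i\to\eta$, the function $y_i$ is $(1+o(1))$-Lipschitz, and it starts from $0$ at a time in $[0,b_i]$. Moreover $|y_i(T)|\ge(1-o(1))(T-b_i)$, for otherwise the straight segment from the vertex to $(T,y_i(T))$ would be timelike. A subsequence thus converges locally uniformly on $(0,1)$ to a $1$-Lipschitz curve starting at $0$ with $|y(T)|\ge T$. Such a curve is $y(T)=Te$ for a unit vector $e$. Setting $\alpha:=\xi(1,e)$ and using step 1, we obtain
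$$
x_i(\nu)\to(\nu,\nu e),\qquad\psi_i(\nu):=\Xi_i(x_i(\nu))\to\alpha\nu,
$$
locally uniformly on $[0,1)$. Fatou's lemma gives
\begin{equation}\label{second}
\liminf_{i\to\infty}\int_0^{\lambda_i(1)}f(x_i)\,\phi_i^{n-2}\,d\nu\ge\frac\Lambda{n-1}-\frac{\alpha^2}{n+1}.
\end{equation}

3. {\em The weight focuses the rays.} Fix $0<s<1$. Since $(\psi_i')^2\ge2\alpha\psi_i'-\alpha^2$,
$$
\int_0^s\nu\,(\psi_i')^2\,d\nu\ge2\alpha\Big(s\psi_i(s)-\int_0^s\psi_i\,d\nu\Big)-\frac{\alpha^2s^2}2\longrightarrow\frac{\alpha^2s^2}2.
$$
Integrating \eqref{Ray}, and using the curvature hypothesis and $\phi_i(\nu)/\nu\to1$, we get
$$
\liminf_{i\to\infty}\frac{1-\phi_i'(s)}{r_i^2}\ge\liminf_{i\to\infty}\frac1{n-2}\int_0^s\phi_i\,(\psi_i')^2\,d\nu\ge\frac{\alpha^2s^2}{2(n-2)}.
$$
Concavity of the power $\frac{n-2}{n-1}$ gives $\rho^{n-2}-a^{n-2}\ge\frac{n-2}{n-1}(\rho^{n-1}-a^{n-1})/\rho$. Combined with \eqref{gap} and Fatou's lemma, this shows for good $T$ that
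$$
\liminf_{i\to\infty}\frac{\rho_i(T)^{n-2}-a_i(T)^{n-2}}{r_i^2}\ge\frac{n-2}T\int_0^Ts^{n-2}\frac{\alpha^2s^2}{2(n-2)}\,ds=\frac{\alpha^2T^n}{2(n+1)}.
$$
One more application of Fatou's lemma, in \eqref{raydeficit}, yields $\liminf r_i^{-2}D_i\ge\beta\alpha^2/(n+1)$. Adding $\beta$ times \eqref{second} cancels $\alpha$ and completes the proof.
\end{proof}

\begin{theorem}[Weighted null energy conditions are $C^0$-closed]\label{T:weighted}
Let $n\ge3$ and $N\in(-\infty,2]\cup[n,\infty]$. Let $g_j,g$ be smooth Lorentzian metrics and $V_j,V$ smooth functions on an $n$-manifold, with $g_j\to g$ and $V_j\to V$ locally uniformly. If $\Rc^{(N,V_j)}_{g_j}\ge0$ on $g_j$-null vectors for each $j$, then $\Rc^{(N,V)}_g\ge0$ on $g$-null vectors.
\end{theorem}

\begin{proof}
The case $N=n$ is Corollary \ref{C:closed}. Otherwise $\kappa\ge0$ in \eqref{conformal}. Put $\Phi_j=\sqrt\kappa\,V_j$ and $\Phi=\sqrt\kappa\,V$, and rename $\tilde g_j,\tilde g$ as $g_j,g$. These metrics still converge locally uniformly. We are given $\Rc_{g_j}\ge d\Phi_j\otimes d\Phi_j$ on null vectors, and must prove the same for $(g,\Phi)$.

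Fix a point $p$ and a unit timelike vector $E_0$ there. Define $\iota_r$ and $g^r$ using $g$, and let $\xi=d\Phi_p$, viewed as a linear function on $\R^n$. Choose $f=\Lambda-\xi^2\ge0$ on $Z$. For a smooth upright metric $h$, let $\mu$ be the measure of $(h,b)$ and abbreviate
$$
B(h,b,r):=r^{-2}\cD(h,b)+\beta\int f\,d\mu.
$$
Lemma \ref{L:small} gives
$$
\lim_{r\to0}\lim_{b\to0}B(g^r,b,r)=B_*:=\frac{\beta\Lambda}{n-1}+\frac\beta{n+1}\langle\Rc_p-\xi\otimes\xi\rangle.
$$
For fixed small $r$ and fixed $b$, Lemma \ref{L:compact} gives
$$
\limsup_{j\to\infty}B(r^{-2}\iota_r^*g_j,b,r)\le B(g^r,b,r),
$$
because $\cA(\chi_0)$ converges, and $\mu$ enters $B$ through integrals of bounded nonnegative functions.

Take $r_i\to0$. Next choose $b_i\to0$ so small that $B(g^{r_i},b_i,r_i)\to B_*$. Finally choose $j(i)$ so large that
$$
h_i:=r_i^{-2}\iota_{r_i}^*g_{j(i)}\to\eta,\qquad\Xi_i:=r_i^{-1}\big(\Phi_{j(i)}\circ\iota_{r_i}-\Phi(p)\big)\to\xi
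$$
uniformly on $Z$, and $\limsup B(h_i,b_i,r_i)\le B_*$. Constant rescalings do not change the Ricci tensor, so $\Rc_{h_i}\ge r_i^2\,d\Xi_i\otimes d\Xi_i$ on null vectors. Lemma \ref{L:lower} now gives $B_*\ge\beta\Lambda/(n-1)$, that is, $\langle\Rc_p-\xi\otimes\xi\rangle\ge0$. Lemma \ref{L:boost} concludes the proof.
\end{proof}

\begin{example}[The range of $N$ is sharp]\label{E:sharp}
Let $2<N<n$, so that $\kappa<0$. On $\R^n$ set
$$
V_j=\frac{\sin jt}j,\qquad\tilde g_j=dt^2-e^{2H_j(t)}|dy|^2,\qquad g_j=e^{2V_j/(n-2)}\tilde g_j,
$$
where $(n-2)H_j''=|\kappa|\cos^2jt$ and $H_j(0)=H_j'(0)=0$. For null $v$ we have $\Rc_{\tilde g_j}(v,v)=-(n-2)H_j''\,dt(v)^2$, so $\Rc^{(N,V_j)}_{g_j}(v,v)=0$ by \eqref{conformal}. Locally uniformly, $V_j\to0$ and $g_j\to g=dt^2-e^{2H}|dy|^2$ with $(n-2)H=|\kappa|t^2/4$. The limit has $\Rc^{(N,0)}_g(v,v)=-\frac12|\kappa|\,dt(v)^2<0$ for every null $v$.
\end{example}

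\begin{remark}[Comparison with McCann's example]
In the example of instability given in \cite{McCann}, the metric is fixed and the weights diverge, so that the measures concentrate on two points. By Theorem \ref{T:weighted}, no example of instability with $N\ge n$ can have metrics and weights converging locally uniformly to smooth limits, however fast its timelike Ricci bounds degenerate.
\end{remark}

\section{Trapped surfaces under uniform perturbation}\label{S:Penrose}

Penrose's theorem has been extended to $C^1$ metrics by Graf \cite{Graf}. Cavalletti, Manini \& Mondino \cite{CMM2} extend it to continuous metrics, with trapping and completeness expressed through a gauge. In those results the trapping hypothesis is imposed on the spacetime whose incompleteness is asserted. Here we impose it only on a nearby metric.

The mechanism is the one behind Lemma \ref{L:compact}. Write $\Box=\dv\nabla$. For a past set $P$, nonnegative expansion of $\p P$ can be expressed as $\int_P\Box\zeta\,d\vol\le0$ for all $\zeta\ge0$ of compact support; compare the area theorem of \cite{CDGH}. This inequality is linear in $D1_P$ and survives uniform limits. To use it we need a distributional counterpart of the strict case of Galloway's maximum principle for null hypersurfaces \cite{Galloway}.

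\begin{lemma}[A weak maximum principle]\label{L:max}
Let $P$ be an open subset of a smooth time-oriented Lorentzian manifold $O$. Assume that
\begin{itemize}
\item[(a)] $\int_P\dv X\,d\vol\ge0$ for every smooth compactly supported vector field $X$ which is everywhere future causal or zero;
\item[(b)] $\int_P\Box\zeta\,d\vol\le0$ for every $0\le\zeta\in C_c^\infty(O)$;
\item[(c)] the coordinate balls about some $x_0\in O$ satisfy $\liminf_{\delta\to0}\delta^{-n}\vol(P\cap B_\delta(x_0))>0$.
\end{itemize}
If $w\in C^\infty(O)$ has future null gradient, $w\le0$ on $P$, and $w(x_0)=0$, then $\Box w(x_0)\ge0$.
\end{lemma}

\begin{proof}
Otherwise there is a smooth compactly supported $0\le\psi\le1$, equal to $1$ near $x_0$, on whose support $\Box w\le-c_0<0$. Let $m=2n+2$ and $\delta>0$, and take
$$
\zeta=\psi^me^{w/\delta},\qquad X=\psi^m\nabla e^{w/\delta}.
$$
Since $\nabla w$ is null, $\Box\zeta-2\dv X=e^{w/\delta}\big(\Box(\psi^m)-\delta^{-1}\psi^m\Box w\big)$. By (a) and (b), the integral of this over $P$ is nonpositive. Using $|\Box(\psi^m)|\le C\psi^{m-2}$, then H\"older's inequality and $e^{w/\delta}\le1$ on $P$, we obtain
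$$
I:=\int_P\psi^me^{w/\delta}\,d\vol\le\frac{C\delta}{c_0}\int_P\psi^{m-2}e^{w/\delta}\,d\vol\le C'\delta\,I^{1-2/m}.
$$
Hence $I\le(C'\delta)^{n+1}$, with $C'$ independent of $\delta$. But $w/\delta$ is bounded on $B_\delta(x_0)$, so (c) gives $I\ge c\,\delta^n$ for some $c>0$ and all small $\delta$. This is a contradiction.
\end{proof}

A spacetime is a connected, time-oriented Lorentzian manifold. A {\bf trapped surface} is a nonempty compact spacelike submanifold of codimension two, without boundary, whose expansion along every future null normal is negative. Norms below refer to a fixed Riemannian metric on $M$.

\begin{theorem}[Penrose's theorem is stable in $C^0$]\label{T:Penrose}
Let $S$ be a trapped surface in a smooth spacetime $(M,g)$ of dimension $n\ge3$, and $U$ a relatively compact open neighbourhood of $S$. There exists $\epsilon>0$ with the following property. Let $(M',g')$ be a smooth spacetime which satisfies $(\NC)$ and has a noncompact Cauchy surface. Suppose $M'$ contains $U$ as an open subset, with $|g'-g|<\epsilon$ on $U$ and with matching time orientation. Then $(M',g')$ is future null geodesically incomplete.
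\end{theorem}

No energy or causality condition is imposed on $g$, and $S$ need not be trapped for $g'$.

\begin{proof}
If not, there are future null complete spacetimes $(M_j,g_j)$ as in the statement, with $g_j\to g$ uniformly on $U$. Fix a compact neighbourhood $K\subset U$ of $S$.

1. {\em Distant light cones touching $S$.} By completeness the set
$$
C_j:=\{\exp_x^{g_j}v\mid x\in K,\ v\mbox{ is future $g_j$-null or zero},\ |v|\le j\}
$$
is compact. It contains $K$. The topological part of Penrose's argument \cite[\S8.2]{HE} shows that, in a spacetime with a noncompact Cauchy surface, the boundary of the future of a nonempty compact set is noncompact. So we can choose a point $o_j\notin C_j$ in the closed set $J^+_{g_j}(S)\setminus I^+_{g_j}(S)$. The past set $P_j:=I^-_{g_j}(o_j)$ is disjoint from $S$, and $\p P_j$ contains a causal curve from some $p_j\in S$ to $o_j$. Along a subsequence, $p_j\to p\in S$.

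2. {\em The limiting past set.} Choose coordinates centred at $p$, with $\p_t$ future-directed, and a cylinder $Q=\{|t|<d,\ |y|<d/4\}$ whose closure lies in $K$, such that $g$ satisfies \eqref{upright} on that closure. So does $g_j$ for large $j$. Since $P_j$ is an open past set with $p_j\in\p P_j$, we then have $P_j\cap Q=\{t<f_j(y)\}$, where $f_j$ is $2$-Lipschitz and $|f_j|\le d/2+o(1)$. Along a subsequence, $f_j\to f$ uniformly and $Df_j\to Df$ weakly-$*$ in $L^\infty$. Let $P:=\{t<f(y)\}\subset Q$, and let $\ll$ denote the chronological relation of $(Q,g)$. We claim that
\begin{equation}\label{past}
x\in\{t\ge f\}\mbox{ and }x\ll x'\quad\mbox{imply}\quad x'\in\{t>f\}.
\end{equation}
Indeed, $x+h\p_t\ll x'-h\p_t$ for some small $h>0$. For large $j$ the same relation holds for $g_j$, and $x+h\p_t\notin P_j$. Hence $x'-h\p_t\notin P_j$, and \eqref{past} follows in the limit.

By \eqref{past} and push-up, the backward flow of a future causal vector field with compact support in $Q$ maps $P$ into itself. Differentiating the volume along this flow gives hypothesis (a) of Lemma \ref{L:max} on $Q$. Hypothesis (c) holds at every point of the graph of $f$, because $f$ is Lipschitz.

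3. {\em The limit has nonnegative expansion.} Let $0\le\zeta\in C_c^\infty(Q)$. Apply Lemma \ref{L:flux} to $P_j$ with $X=\nabla^{g_j}\zeta$, and integrate by parts along each past-directed ray from $o_j$. The boundary term vanishes at the vertex and is nonnegative at the other end. By (NC) and \eqref{Ray}, $A'\le(n-2)A/\lambda$. Therefore
\begin{equation}\label{comparison}
\int_{P_j}\Box_{g_j}\zeta\,d\vol_{g_j}\le(n-2)\int_{S^{n-2}}\int_0^{c(e)}\frac{\zeta A}\lambda\,d\lambda\,de.
\end{equation}
At a point $x\in Q$ of such a ray, $-\lambda k$ is future null and $\exp_x^{g_j}(-\lambda k)=o_j\notin C_j$. Thus $\lambda|k|>j$. Also $|k|\le C\,g_j(-\p_t,k)$ with $C$ independent of $j$, since $\p_t$ is uniformly timelike. A second use of Lemma \ref{L:flux}, with $X=-\zeta\p_t$, bounds the right side of \eqref{comparison} by
$$
\frac{(n-2)C}j\int_{P_j}\dv\nolimits_{g_j}(\zeta\p_t)\,d\vol_{g_j}
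=\frac{(n-2)C}j\int\big(\zeta\,|\det g_j|^{1/2}\big)(f_j(y),y)\,dy\longrightarrow0.
$$
To treat the left side, put $X_j^\nu=|\det g_j|^{1/2}\sum_lg_j^{\nu l}\p_l\zeta$. By the divergence theorem that side equals
$$
\int\Big[X_j^0(f_j(y),y)-\sum_{i=1}^{n-1}X_j^i(f_j(y),y)\,\p_if_j(y)\Big]dy.
$$
The functions $X_j^\nu(f_j(y),y)$ converge uniformly and $\p_if_j$ converges weakly-$*$. The limit is the corresponding expression for $g$ and $f$, namely $\int_P\Box_g\zeta\,d\vol_g$. Hence hypothesis (b) holds on $Q$.

4. {\em The contradiction.} The curves from $p_j$ to $o_j$ leave $K$. A subsequence of their initial segments converges, as in (F2), to a nonconstant future $g$-causal curve $\sigma$ from $p$ lying in the graph of $f$. Since $S\cap Q\subset\{t\ge f\}$, \eqref{past} shows that neither $\sigma$ nor $P$ meets the chronological future of $S\cap Q$ in $Q$. Therefore $\sigma$ is, up to parameterization, a null geodesic normal to $S$ \cite[Theorem 10.51]{ONeill}.

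For $z\in S$ near $p$ and small $|h|$, choose a future null normal $k_{h,z}$ to the translated surface $S+h\p_t$ at $z+h\p_t$, depending smoothly on $(h,z)$, with $k_{0,p}$ tangent to $\sigma$. The map
$$
(h,z,\lambda)\longmapsto\exp^g_{z+h\p_t}(\lambda k_{h,z})
$$
is a diffeomorphism from a product neighbourhood of $(0,p,0)$ onto a neighbourhood of $p$ in $Q$. Define $w:=h$ there. The level sets of $w$ are null hypersurfaces and $\p_tw(p)=1$, so $\nabla w$ is future null near $p$. Moreover $\Box w(p)$ is the expansion of $S$ along $\nabla w$, which is negative. Shrink the product neighbourhood so that $\Box w<0$ throughout, and let $O$ be the image of its part with $\lambda>0$.

Points of $O$ with $w>0$ lie in the chronological future of $S\cap Q$, so $w\le0$ on $P\cap O$. Any $x_0\in\sigma\cap O$ close to $p$ lies on the graph of $f$ and has $w(x_0)=0$. Lemma \ref{L:max}, applied to $P\cap O$, gives $\Box w(x_0)\ge0$. This contradiction proves the theorem.
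\end{proof}

Several questions remain. Condition (NI) uses the manifold structure and the continuity of the metric, whereas $\NC^e_q(N)$ is defined on general metric-measure spacetimes. We do not know whether \eqref{area} has a stable counterpart in that generality, nor whether $\NC^e_q(n)$ implies (NI) for continuous metrics. The metric $g'$ in Theorem \ref{T:Penrose} is smooth, and a singularity theorem for continuous metrics under (NI) alone would require a notion of completeness, perhaps one based on the volume of shells. Finally, McCann suggested that the weak and dominant energy conditions might be more stable than the null condition. Corollary \ref{C:closed} shows that a smooth uniform limit of metrics satisfying either of them satisfies at least (NC). Our argument does not decide whether it inherits the stronger condition.

\begin{thebibliography}{99}

\bibitem{Bamler} R.~H. Bamler. A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature. {\em Math. Res. Lett.}, 23:325--337, 2016.

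\bibitem{BP} C.~Bavard and P.~Pansu. Sur le volume minimal de $\R^2$. {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 19:479--490, 1986.

\bibitem{BEE} J.~K. Beem, P.~E. Ehrlich, and K.~L. Easley. {\em Global Lorentzian geometry}. Marcel Dekker, second edition, 1996.

\bibitem{Octet} T.~Beran, M.~Braun, M.~Calisti, N.~Gigli, R.~J. McCann, A.~Ohanyan, F.~Rott, and C.~S\"amann. A nonlinear d'Alembert comparison theorem and causal differential calculus on metric measure spacetimes. arXiv:2408.15968.

\bibitem{BGG} S.~Burgos, L.~Garc\'\i a-Heveling, and M.~Graf. On the affine parametrization of null geodesics in low regularity. arXiv:2608.24609.

\bibitem{CMM1} F.~Cavalletti, D.~Manini, and A.~Mondino. Optimal transport on null hypersurfaces and the null energy condition. arXiv:2408.08986.

\bibitem{CMM2} F.~Cavalletti, D.~Manini, and A.~Mondino. On the geometry of synthetic null hypersurfaces. arXiv:2506.04934.

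\bibitem{CMM3} F.~Cavalletti, D.~Manini, and A.~Mondino. The null energy condition through the lens of optimal transport: smooth and non-smooth spacetimes. arXiv:2609.16942.

\bibitem{CM} F.~Cavalletti and A.~Mondino. Optimal transport in Lorentzian synthetic spaces, synthetic timelike Ricci curvature lower bounds and applications. arXiv:2004.08934.

\bibitem{CCM} Y.~Choquet-Bruhat, P.~T. Chru\'sciel, and J.~M. Mart\'\i n-Garc\'\i a. The light-cone theorem. arXiv:0905.2133.

\bibitem{CDGH} P.~T. Chru\'sciel, E.~Delay, G.~J. Galloway, and R.~Howard. Regularity of horizons and the area theorem. {\em Ann. Henri Poincar\'e}, 2:109--178, 2001.

\bibitem{CG} P.~T. Chru\'sciel and J.~D.~E. Grant. On Lorentzian causality with continuous metrics. {\em Classical Quantum Gravity}, 29:145001, 2012.

\bibitem{Galloway} G.~J. Galloway. Maximum principles for null hypersurfaces and null splitting theorems. {\em Ann. Henri Poincar\'e}, 1:543--567, 2000.

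\bibitem{GS} G.~W. Gibbons and S.~N. Solodukhin. The geometry of small causal diamonds. arXiv:hep-th/0703098.

\bibitem{Graf} M.~Graf. Singularity theorems for $C^1$-Lorentzian metrics. {\em Comm. Math. Phys.}, 378:1417--1450, 2020.

\bibitem{Grant} J.~D.~E. Grant. Areas and volumes for null cones. arXiv:1008.0524.

\bibitem{GW} S.~R. Green and R.~M. Wald. New framework for analyzing the effects of small scale inhomogeneities in cosmology. {\em Phys. Rev. D}, 83:084020, 2011.

\bibitem{Gromov} M.~Gromov. Dirac and Plateau billiards in domains with corners. {\em Cent. Eur. J. Math.}, 12:1109--1156, 2014.

\bibitem{HE} S.~W. Hawking and G.~F.~R. Ellis. {\em The large scale structure of space-time}. Cambridge University Press, 1973.

\bibitem{Ketterer} C.~Ketterer. Characterization of the null energy condition via displacement convexity of entropy. {\em J. Lond. Math. Soc. (2)}, 109, 2024. arXiv:2304.01853.

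\bibitem{McCann} R.~J. McCann. A synthetic null energy condition. {\em Comm. Math. Phys.}, 405, 2024. arXiv:2304.14341.

\bibitem{MRS} A.~Mondino, V.~Ryborz, and C.~S\"amann. Stability of synthetic timelike Ricci bounds under $C^0$-limits and applications to impulsive gravitational waves. arXiv:2605.03172.

\bibitem{ONeill} B.~O'Neill. {\em Semi-Riemannian geometry with applications to relativity}. Academic Press, 1983.

\bibitem{Penrose} R.~Penrose. Gravitational collapse and space-time singularities. {\em Phys. Rev. Lett.}, 14:57--59, 1965.

\bibitem{RS} L.~Randall and R.~Sundrum. An alternative to compactification. {\em Phys. Rev. Lett.}, 83:4690--4693, 1999.

\bibitem{WW} E.~Woolgar and W.~Wylie. Cosmological singularity theorems and splitting theorems for $N$-Bakry-\'Emery spacetimes. {\em J. Math. Phys.}, 57:022504, 2016.

\end{thebibliography}

\end{document}
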